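# Rational curves on low degree hypersurfaces approximate the double loop space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cohen–Jones–Segal conjecture for every smooth complex hypersurface of degree $d\ge3$ in $\mathbb P^n$ with $n\ge 2d$. The result holds for homotopy groups and integral homology, with a linear stable range. We also find the optimal bound on $n$ for all spaces of rational curves on all smooth hypersurfaces of degree $d$ to be irreducible of the expected dimension: it is $n\ge 2d-2$ when $d\ge4$. Finally, we prove Birch's theorem over $\mathbb F_q(t)$, for large $q$, with $4d-3$ variables.

## 1. Introduction

Let $X\subset\mathbb P^n$ be a smooth complex complete intersection. Write $\mathrm{Mor}_e(X)$ for the scheme of degree $e$ morphisms $\mathbb P^1\to X$, and $\mathrm{Mor}^*_e(X)$ for the subscheme of those sending $\infty$ to a given point.

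The theory of rational simple connectedness rests on an analogy between these spaces and loop spaces. With this motivation, Pan [Pa] described the curves of degree $m$ through $m$ general points, and observed how little is known about such spaces when $X$ has no large group action. The Cohen–Jones–Segal conjecture [CJS] makes the analogy literal. It predicts that, for Fano $X$, the space $\mathrm{Mor}_e^*(X)$ approximates the degree $e$ component $\Omega^2_eX$ of the double loop space as $e\to\infty$.

**Theorem A.** *Let $X\subset\mathbb P^n$ be any smooth hypersurface of degree $d\ge3$ with $n\ge2d$, with any base point. The inclusions*
$$\mathrm{Mor}^*_e(X)\hookrightarrow\Omega^2_eX,\qquad \mathrm{Mor}_e(X)\hookrightarrow\mathrm{Map}_e(S^2,X)$$
*induce isomorphisms on $\pi_i$ and on $H_i(-,\mathbb Z)$ for*
$$i\le\frac{n+1-2d}{2(n+1-d)}\,e-\kappa,$$
*where $\kappa$ depends only on $n$.*

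In particular, $\pi_i(\mathrm{Mor}_e^*(X))\cong\pi_{i+2}(X)$ for positive $i$ in this range.

**Theorem B.** *Let $X\subset\mathbb P^n$ be any smooth complete intersection of type $(d_1,\dots,d_c)$, with $d_i\ge2$ and $d=\sum d_i$. Suppose*
$$n\ge d+\max\{c(d-c-1),\,c+1\}.$$
*Then for every $e\ge1$, $\mathrm{Mor}_e(X)$ is an irreducible normal local complete intersection of dimension $(n+1-d)e+\dim X$.*

For hypersurfaces this bound is optimal in every degree. For $d\ge4$ it reads $n\ge2d-2$. If $3\le n\le2d-3$, the Fermat hypersurface contains a linear $\mathbb P^{m-1}$ with $m=\lfloor (n+1)/2\rfloor>n+1-d$. Maps to this subspace form a family of dimension $m(e+1)-1$, which is too large when $e\gg0$. For $d=2,3$, irreducibility fails for the quadric surface and for the cubic threefold, where multiple covers of lines form a component.

**Theorem C.** *Let $F\in\mathbb F_q[t][x_1,\dots,x_N]$ be a form of degree $d\ge3$ that is smooth over $\mathbb F_q(t)$, with coprime coefficients of maximal degree $b$. Suppose that $\operatorname{char}\mathbb F_q>d$, that $N>4(d-1)$, and that $q\ge d^{2dN/(N-4d+4)}$. Then for some $\epsilon>0$,*
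$$\#\{x\in\mathbb F_q[t]^N:\deg x\le e,\ F(x)=0\}=q^{N(e+1)-(de+b+1)}\big(\mathfrak S+O_{F,q}(q^{-\epsilon e})\big),$$
*where $\mathfrak S$ is the absolutely convergent product of the local densities over all places.*

### Previous results

The Cohen–Jones–Segal conjecture was known for projective spaces [Se], flag varieties [BHMM], toric varieties [Gu] and related varieties with large group actions. A homological form was known for quintic and quartic del Pezzo surfaces [DT, DLTT]. Browning and Sawin [BS1] studied the compactly supported cohomology of spaces of curves on affine hypersurfaces, with $n$ exponential in $d$. I know of no earlier case of Theorem A.

Irreducibility and expected dimension were known for *general* hypersurfaces with $d\le n-2$ [RY]; see also [JLR]. For *every* smooth hypersurface they were known in these cases:

- cubics with $n\ge5$ [CS];
- $n$ exponential in $d$, for instance $n+1>(2d-1)2^{d-1}$ [BS2], with analogues for complete intersections [BVY];
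- $n\ge(e+1)d-e$ [BR];
- lines, for $d\le n-2$, by Yu's recent proof of the Debarre–de Jong conjecture [Yu].

Hase-Liu [HL] recently brought the function field circle method down to a quadratic range, proving the formula of Theorem C for $N>2d(d-1)$. His condition on $q$ is milder than ours.

### Method

Section 2 extends Yu's inequality for the Nash normal bundle from lines to all curves. A fibre of a Mori fibre space replaces his cone of lines. Section 3 uses this to bound the obstruction space of a curve by the codimension of its family. The use of adjoint divisors and slopes follows [LT, LRT].

Section 4 is a topological circle method. It combines ideas of [BS1], the critical loci used by Pugin, Sawin and Hase-Liu (see [HL]), and the resolutions of Vassiliev and Mostovoy [Va, Mo]. The main new point there is that the major arcs contain a Vassiliev resolution, which yields the comparison with continuous maps. Section 5 proves Theorem C and is independent of the other proofs.

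**Conventions.** Put $N=n+1$. In Sections 2–4 we work over $\mathbb C$, and $O(1)$ is bounded in terms of $n$ alone. A real curve class is *movable* if it is nonnegative on all effective divisors. A map $x:\mathbb P^1\to X$, possibly constant, is *free* if $x^*T_X$ is globally generated. The based and unbased morphism schemes are smooth of the expected dimension at free maps.

## 2. Adjoint divisors on subvarieties

We use two results of birational geometry.

- A projective $\mathbb Q$-factorial klt pair whose log canonical divisor is not pseudo-effective has a minimal model program ending in a Mori fibre space [BCHM, Cor. 1.3.3].
- If $(Y,\sum b_iB_i)$ is $\mathbb Q$-factorial and log canonical, and the Weil divisors $B_i$ all contain a subvariety $Z$, then $\sum b_i\le\operatorname{codim}Z$. This is [Ko, Thm. 18.22], applied after cutting by general hyperplanes.

**Lemma 2.1.** *Let $Y$ be a smooth projective variety and $H$ a base point free divisor. Let*
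$$0\to\mathcal N\to E\to\bigoplus_{i=1}^c\mathcal O(k_iH)\to0$$
*be an exact sequence of vector bundles, with $E$ globally generated, $k_i\ge1$ and $\operatorname{rk}\mathcal N=\rho\ge1$. Put $G=c_1(E)$. Let $\lambda\ge0$ and $a>c\rho+1$ be rational.*

*If $L=K_Y+\lambda G+aH$ is not pseudo-effective, then there is a movable class $\gamma$ with $L\cdot\gamma<0$ and $c_1(\mathcal N)\cdot\gamma\ge0$.*

*Proof.* Represent $\lambda G+aH$ by a klt boundary, using many general members of $|G|$ and $|H|$ with small coefficients. Run the minimal model program to obtain $Y\dashrightarrow Y'$ and a Mori fibre space $Y'\to B$, with general fibre $P$. Primes denote pushforwards. Put $m=c\rho+1$. By the second result above, the base locus of the pushforward of $|H|$ has codimension at least $a>m$.

Let $\gamma$ be a general complete intersection curve in $P$. It avoids the locus, of codimension at least two, where $Y'\dashrightarrow Y$ is not a local isomorphism. So it defines a movable class on $Y$ with $L\cdot\gamma<0$.

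If $H\cdot\gamma=0$, then $c_1(\mathcal N)\cdot\gamma=G\cdot\gamma\ge0$. Otherwise, since the relative Picard number is one, $H'|_P$ is ample and $G'|_P\equiv qH'|_P$ with $q=G\cdot\gamma/H\cdot\gamma$. We must show $q\ge\sum k_i$.

First, $\dim P\ge m$. If not, $P$ misses the base locus, so $H'|_P$ is Cartier. The variety $P$ is klt and $-K_P-aH'$ is ample. Kawamata–Viehweg vanishing then gives $\chi(P,-jH')=0$ for $j=1,\dots,m$. This is impossible for a nonzero polynomial of degree less than $m$.

Cut $P$ by general very ample divisors down to a variety $Z$ of dimension $m$. It misses the base locus. Let $\tilde Z$ be a resolution of its strict transform on a common resolution of $Y$ and $Y'$. On $\tilde Z$ the pullbacks of $H$ and $H'$ agree. As $G$ is nef, the negativity lemma shows that $G'-G$ is effective on $\tilde Z$. Hence
$$H^m>0,\qquad G\cdot H^{m-1}\le qH^m\qquad\text{on }\tilde Z.$$

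Choose $\rho$ general sections of $E|_{\tilde Z}$. By global generation, their images in $\bigoplus\mathcal O(k_iH)$ vanish simultaneously on a smooth curve $\Gamma$ of class $(\prod k_i)^\rho H^{m-1}$. Along $\Gamma$ they are sections of $\mathcal N$. They are linearly dependent at only finitely many points of $\Gamma$, because the dependent tuples in $\mathcal N_z^{\oplus\rho}$ have codimension $m$ in $E_z^{\oplus\rho}$. Thus $c_1(\mathcal N)\cdot H^{m-1}\ge0$. Since $c_1(\mathcal N)=G-\sum k_iH$, we obtain $q\ge\sum k_i$. ∎

**Proposition 2.2.** *Let $X\subset\mathbb P^n$ be a smooth complete intersection of type $(d_1,\dots,d_c)$, with $d_i\ge2$ and $d=\sum d_i$. Let $Y$ be a resolution of a subvariety of codimension $\rho\ge1$ in $X$, and let $H$ be the hyperplane class. Then $K_Y+a_\rho H$ is pseudo-effective, where*
$$a_\rho=\min\big\{N-c-\rho,\ \max\{N-d-\rho,\ c\rho+1\}\big\}.$$

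*Proof.* A general projection to $\mathbb P^{\dim Y}$ shows that $K_Y+(\dim Y+1)H$ is effective. This gives the first term of the minimum.

The assertion does not depend on the resolution, so we may assume the Gauss map is a morphism on $Y$. The quotients of $\mathbb C^N$ by the affine tangent spaces then extend to a globally generated bundle $E$ of rank $c+\rho$. The Jacobian matrix of $X$ gives a surjection $E\to\bigoplus\mathcal O((d_i-1)H)$, with kernel $\mathcal N$ of rank $\rho$.

The map $T_Y\to\ker(T_{\mathbb P^n}|_Y\to E(H))$ is generically bijective. Taking its determinant shows that
$$K_Y+(N-d-\rho)H-c_1(\mathcal N)$$
is effective. Let $a>\max\{N-d-\rho,c\rho+1\}$ be rational. If $K_Y+aH$ were not pseudo-effective, Lemma 2.1 with $\lambda=0$ would give a movable $\gamma$ with
$$0>(K_Y+aH)\cdot\gamma\ge c_1(\mathcal N)\cdot\gamma\ge0.$$
Now let $a$ decrease to the bound. ∎

We recall a standard estimate. Suppose an irreducible family $S$ of maps from $\mathbb P^1$ dominates a projective variety with resolution $Y$. Its general member lifts to $Y$ and is free there, by generic smoothness. If $\gamma$ is the class of the lift, then
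$$\dim S\le-K_Y\cdot\gamma+\dim Y.\tag{1}$$
An irreducible family $S\subset\mathrm{Mor}_e(X)$ of non-free maps sweeps out a subvariety of some codimension $\rho\ge1$. So Proposition 2.2 gives
$$\dim S\le a_\rho e+\dim X-\rho.\tag{2}$$

**Proof of Theorem B.** Put $\mu_e=(N-d)e+\dim X$. We have $a_\rho\le N-d$ for every $\rho\ge1$: use the first term of the minimum if $\rho\ge d-c$, and the second otherwise. Also $a_1\le N-d-1$. By (2), the non-free maps form a set of dimension at most $\mu_e-2$.

Let $Q_e\subset\mathbb P^{N(e+1)-1}$ be the scheme of $N$-tuples of binary forms of degree $e$ satisfying the equations of $X$. It is cut out by $de+c$ equations, so it is nonempty and all its components have dimension at least $\mu_e$. It contains $\mathrm{Mor}_e(X)$ as an open subscheme. The tuples whose greatest common divisor has degree $j\ge1$ form a set of dimension at most $j+\mu_{e-j}\le\mu_e-2$.

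Thus $Q_e$ is a complete intersection that is smooth in codimension one. It is therefore normal and connected, hence irreducible, and $\mathrm{Mor}_e(X)$ is dense in it. ∎

## 3. Obstructions versus codimension

In Sections 3 and 4, $X=\{F=0\}$ is as in Theorem A. Put
$$\lambda=\frac{N-d}{d}>1,\qquad\delta=1-\frac1\lambda=\frac{N-2d}{N-d}\in(0,1).$$
Now $a_\rho\le N-d-1$ for all $\rho\ge1$, as one sees by separating the cases $\rho\ge d$ and $\rho<d$. So every family $S\subset\mathrm{Mor}_e(X)$ of non-free maps satisfies
$$\dim S\le(N-d-1)e+O(1).\tag{3}$$

We use slopes with respect to a movable class $\gamma$. Harder–Narasimhan filtrations exist, and maximal slopes add under reflexive tensor products [GKP]. For a morphism $f:Y\to X$ from a smooth projective variety, let $T_f=\ker(df)$ and put
$$\varepsilon(Y,\gamma)=\max\{\deg_\gamma\mathcal F:\ 0\subseteq\mathcal F\subseteq T_f\}\ge0.$$

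**Proposition 3.1.** *For every such $f$, every movable $\gamma$, and every torsion-free quotient $\mathcal M$ of $f^*T_X$,*
$$\big(K_Y+(N-d)H+\lambda c_1(\mathcal M)\big)\cdot\gamma+\varepsilon(Y,\gamma)\ge0.\tag{4}$$

*Proof.* We may pass to a higher birational model of $Y$ and pull back $\gamma$. The pulled-back class is movable and vanishes on exceptional divisors, so no term of (4) changes.

*Step 1: monotonicity.* Let $\pi:Y\to Y'$ be a surjective morphism over $X$, with $Y'$ smooth and projective. Then
$$K_Y\cdot\gamma+\varepsilon(Y,\gamma)\ge K_{Y'}\cdot\pi_*\gamma+\varepsilon(Y',\pi_*\gamma).\tag{5}$$
Indeed, the left side is the maximum of $\deg_\gamma\det(T_Y/\mathcal F)^*$ over saturated $\mathcal F\subset T_f$. Given such a subsheaf $\mathcal F'$ on $Y'$, let $\mathcal F$ be its saturated preimage under $d\pi$. Pullback of differential forms gives a nonzero map $\pi^*\det(T_{Y'}/\mathcal F')^*\to\det(T_Y/\mathcal F)^*$. This proves (5).

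Taking $Y'$ to be a resolution of $f(Y)$ proves (4) for $\mathcal M=0$. Here we use Proposition 2.2 if $f(Y)\ne X$, and adjunction if $f(Y)=X$. For general $\mathcal M$ we use induction on $\dim Y$, the case of a point being trivial.

*Step 2: the case $\varepsilon(Y,\gamma)>0$.* We may assume $\mathcal M=f^*T_X/\mathcal P$, where $\mathcal P$ is the part of the Harder–Narasimhan filtration with nonnegative slopes, since this quotient has the least degree. It defines a rational map $g$ from $Y$ to a Grassmann bundle of $T_X$.

The derivative of $g$ along the fibres of $f$ is a homomorphism $T_f\to\mathcal Hom(\mathcal P,\mathcal M)^{**}$. Every nonzero subsheaf of the target has negative degree, whereas $T_f$ has a subsheaf of positive degree. So this homomorphism is not injective, and the image of $g$ has dimension less than $\dim Y$.

Let $Y'$ resolve the closure of that image. After modifying $Y$, we have a morphism $Y\to Y'$ under which the tautological quotient pulls back to $\mathcal M$. Now (4) follows from (5) and induction.

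*Step 3: the case $\varepsilon(Y,\gamma)=0$.* We may assume that $\mathcal M$ is locally free of rank $\rho\ge1$. Pushing out the normal sequence of $X$ gives
$$0\to\mathcal M(-H)\to E\to\mathcal O((d-1)H)\to0.$$
Here $E$ is a quotient of $f^*T_{\mathbb P^n}(-1)$, so it is globally generated. The divisor in (4) equals
$$L=K_Y+\lambda c_1(E)+\lambda(\rho+1)H.$$

Suppose $L\cdot\gamma<0$. Since $\lambda>1$, Lemma 2.1 gives a movable $\gamma_1$ with $L\cdot\gamma_1<0$ and $c_1(\mathcal M)\cdot\gamma_1\ge0$. Hence $(K_Y+(N-d)H)\cdot\gamma_1<0$, and the case $\mathcal M=0$ forces $\varepsilon(Y,\gamma_1)>0$.

Put $\gamma_t=(1-t)\gamma+t\gamma_1$. The function $\varepsilon(Y,\gamma_t)$ on $[0,1]$ is finite and is a supremum of affine functions, so it is continuous. Choose $t$ with
$$0<\varepsilon(Y,\gamma_t)<\min\{-L\cdot\gamma,\,-L\cdot\gamma_1\}.$$
Then (4) fails for $\gamma_t$, contradicting Step 2. ∎

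For a map $x$ with $x^*T_X=\bigoplus\mathcal O(m_i)$, put
$$\nu(x)=\sum\max(0,-m_i)=h^1(x^*T_X\otimes\mathcal O_{\mathbb P^1}(-1)).$$

**Corollary 3.2.** *If $S\subset\mathrm{Mor}_e(X)$ is irreducible and $\nu(x)=\nu>0$ on $S$, then*
$$\dim S+\nu\le(N-d-\delta)e+O(1).$$

*Proof.* Shrink $S$ so that it is smooth and the splitting type is constant. The negative quotients of the bundles $x^*T_X$ define a map from $S\times\mathbb P^1$ to a Grassmann bundle of $T_X$. Let $Y$ resolve the closure of its image. It carries a tautological subbundle $\mathcal P$ and quotient $\mathcal M$. Let $\gamma$ be the movable class of the general lifted curve.

The sheaf $T_f$ embeds in $\mathcal Hom(\mathcal P,\mathcal M)$, which restricts to a sum of negative line bundles on these curves. Hence $\varepsilon(Y,\gamma)=0$. Since $\dim Y=O(1)$ and $\deg_\gamma\mathcal M=-\nu$, (1) and (4) give
$$\dim S+\lambda\nu\le(N-d)e+O(1).$$
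Add $1/\lambda$ times this inequality to $\delta$ times (3). ∎

## 4. Proof of Theorem A

### 4.1. Set-up

We treat the based and unbased cases together. Let $V=H^0(\mathcal O_{\mathbb P^1}(e))^N$ and $\mathcal L=\mathcal O_{\mathbb P^1}(de)$. In the based case, require in addition that $x(\infty)$ lie in the line representing the base point, and replace $\mathcal L$ by $\mathcal L(-\infty)$. Put $W=H^0(\mathcal L)$ and
$$\Phi:V\to W,\quad \Phi(x)=F(x),\qquad u=\dim V=Ne+O(1),\quad w=\dim W=de+O(1).$$

Let $U\subset V$ consist of the nowhere vanishing tuples, and put $M=U\cap\Phi^{-1}(0)$. Then $M/\mathbb C^*$ is our morphism space. Let $M^{\rm fr}\subset M$ be the open set of free maps. The differential of $\Phi$ is surjective along $M^{\rm fr}$.

For $\alpha\in W^*$, put $P_\alpha=\alpha\circ\Phi$. Let $\sigma(\alpha)$ be the codimension in $V$ of the critical locus of $P_\alpha$.

An effective divisor $Z$ *supports* $\alpha$ if $\alpha$ kills $H^0(\mathcal L(-Z))$. The *rank* of $\alpha$ is the least degree of such a divisor. If two divisors of degree at most $e$ support $\alpha$, so does their greatest common divisor. Hence a functional of rank at most $e$ has a unique minimal support. The functionals of rank at most $r$ form a closed subvariety of dimension at most $2r$.

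### 4.2. The minor arc estimate

**Lemma 4.1.** *Let $r\le e$. Let $T\subset W^*$ be an irreducible locally closed subvariety on which the rank is at least $r$ and $\sigma$ is constant. Then*
$$\sigma-2\dim T\ge\delta r-O(1).$$

*Proof.* We bound from both sides the dimension of
$$\mathcal C=\{(x,\alpha)\in V\times T:\ \Phi(x)=0,\ \alpha\circ d\Phi_x=0\}.$$

*Lower bound.* We may assume $T$ is smooth; put $\tau=\dim T$. Choose a component $\Sigma$ of $\{\alpha\circ d\Phi_x=0\}\subset V\times T$ that dominates $T$ with general fibre of dimension $u-\sigma$. Its fibres are closed cones.

Euler's identity gives $\alpha(\Phi(x))=0$ on $\Sigma$. Differentiating gives $\dot\alpha(\Phi(x))=0$ for every tangent vector $(\dot x,\dot\alpha)$ to $\Sigma$. By generic smoothness, $\Phi$ maps the general fibre $\Sigma_\alpha$ into the annihilator of $T_\alpha T$, which has dimension $w-\tau$. So $\Phi=0$ imposes at most $w-\tau$ conditions on this cone, and
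$$\dim\mathcal C\ge u-w+2\tau-\sigma.$$

*Upper bound.* It remains to show $\dim\mathcal C\le(N-d)e-\delta r+O(1)$. The part with $x=0$ has dimension at most $w$, which satisfies this bound.

If $x\neq0$, write $x=hx'$, where $\deg h=j$ and $x'$ represents a point of $\mathrm{Mor}_{e-j}(X)$. Then
$$d\Phi_x(y)=h^{d-1}\,\nabla F(x')\cdot y.$$
The kernel of $\nabla F(x'):\mathcal O(e-j)^N\to\mathcal O(d(e-j))$ is an extension of $x'^*T_X$ by $\mathcal O$. So, as $y$ runs through the tuples vanishing at $\infty$, the forms $\nabla F(x')\cdot y$ fill a subspace of codimension at most $\nu(x')$ among the forms of their degree vanishing at $\infty$. Consequently:

- the possible $\alpha$ lie in a vector space of dimension at most $(d-1)j+1+\nu(x')$;
- if $x'$ is free, they all have rank at most $(d-1)j+1$.

For free $x'$ we therefore have $r\le(d-1)j+1$, and the contribution to $\dim\mathcal C$ is at most
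$$(N-d)(e-j)+dj+O(1)\le(N-d)e-\delta r+O(1),$$
because $N-2d\ge\delta(d-1)$. For non-free $x'$, Corollary 3.2 bounds the contribution by
$$(N-d-\delta)(e-j)+dj+O(1)\le(N-d-\delta)e+O(1).\qquad∎$$

### 4.3. Topological tools

For a locally closed semialgebraic set $A$, put
$$\operatorname{cd}A=\sup\{i:H^i_c(A,\mathbb Z)\ne0\}\le\dim_{\mathbb R}A.$$
Call $A$ *null* if $H_c^*(A,\mathbb Z)=0$. Closed half-spaces, nonzero closed orthants and half-open intervals are null. The Leray spectral sequence with compact supports gives the following principle.

**(F)** Let $A\to B$ be a continuous semialgebraic map and $B=\bigsqcup B_j$ a finite semialgebraic partition. If all fibres over $B_j$ have $\operatorname{cd}\le m-\dim_{\mathbb R}B_j$, then $\operatorname{cd}A\le m$. If all fibres are null, so is $A$.

By Kato and Matsumoto [KM], the Milnor fibre of a function whose critical locus has codimension $\sigma$ is $(\sigma-2)$-connected. For a nonzero homogeneous $P$ on $\mathbb C^u$, the set $\{\operatorname{Re}P<0\}$ is homotopy equivalent to the Milnor fibre. Alexander duality gives
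$$\operatorname{cd}\{\operatorname{Re}P\ge0\}\le2u-\sigma.\tag{6}$$
This also holds for $P=0$.

**Lemma 4.2 (sieve).** *Let $R\subset A\times\mathbb P^1$ be closed and semialgebraic. For finite $D\subset\mathbb P^1$, put $A_D=\{a:\{a\}\times D\subset R\}$. Let $A^\circ\subset A$ be the complement of the projection of $R$. Suppose that, for some $s\ge0$,*
$$\operatorname{cd}A_D\le m-5|D|\ \text{ if }|D|\le s,\qquad\dim_{\mathbb R}A_D\le m-5|D|\ \text{ if }|D|=s+1.$$
*Then $\operatorname{cd}A^\circ\le m$.*

*Proof.* Using monomials on $S^2\subset\mathbb R^3$, choose a polynomial map $\iota:\mathbb P^1\to\mathbb R^J$ whose first coordinate is $1$ and which sends any $2s$ distinct points to independent vectors. Let
$$\tilde A=\Big\{\Big(a,\sum_{i=1}^jt_i\iota(p_i)\Big):\ 0\le j\le s,\ t_i>0,\ (a,p_i)\in R,\ p_i\text{ distinct}\Big\}.$$
This is closed in $A\times\mathbb R^J$. Its stratum with exactly $j$ terms maps to a set of dimension $3j$ in $\mathbb R^J$, with fibres $A_D$. Hence $\operatorname{cd}\tilde A\le m$.

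The set $A^\circ\times0$ is open in $\tilde A$. Project its complement to $A\setminus A^\circ$. The fibres are nonzero closed orthants, except over the union of the $A_D$ with $|D|=s+1$. That union has dimension at most $m-3(s+1)$, and all fibres have dimension at most $3s$. So the complement has $\operatorname{cd}\le m-3$. Apply the long exact sequence for $H^*_c$. ∎

**Lemma 4.3.** *There is a compact semialgebraic set $\Theta\subset\mathbb P^n\setminus X$, of real dimension $n$, with the following properties.*

1. *The inclusion $X\to\mathbb P^n\setminus\Theta$ is a homotopy equivalence.*
2. *Put $\Omega=\{v\in\mathbb C^N\setminus0:\operatorname{Re}F(v)\ge0\}$ and $\Lambda=\{v\ne0:[v]\in\Theta,\ F(v)\in\mathbb R_{>0}\}$. Then $H_c^*(\Omega)\to H^*_c(\Lambda)$ is an isomorphism.*

*Proof.* For the Fermat hypersurface, take $\Theta_0=\{[v]:v_i^d\ge0\text{ for all }i\}$. The complement of the hypersurface has the $d$-fold cover $\{\sum v_i^d=1\}$, and the preimage of $\Theta_0$ is a deformation retract of this cover [Ph]. So the inclusion of $\Theta_0$ in the complement is a homotopy equivalence.

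By Ehresmann's theorem, a diffeomorphism of $\mathbb P^n$ takes the Fermat hypersurface to $X$. Approximate it in the $C^1$ topology by a semialgebraic diffeomorphism, and let $\Theta$ be the image of $\Theta_0$. Then $\Theta\to\mathbb P^n\setminus X$ is a homotopy equivalence. By duality, $X\to\mathbb P^n\setminus\Theta$ is a homology equivalence. Both spaces are simply connected, which proves (1).

Both sets in (2) are products of $\mathbb R_{>0}$ with their compact intersections with the unit sphere. The intersection for $\Omega$ is a manifold with boundary. Its interior deformation retracts, by scalar rotations, onto $\{|v|=1,\ F(v)>0\}$. This last space is a $d$-fold cover of $\mathbb P^n\setminus X$, and it meets $\Lambda$ in the preimage of $\Theta$. This proves (2). ∎

Let $\hat\Theta\subset\mathbb C^N$ be the closed cone over $\Theta$. It has real codimension $n$. For a space $E$ of sections of $\mathcal O(e)^N$, let $E^\Theta$ be the open set of sections that avoid $\hat\Theta$ everywhere. Thus $M\subset V^\Theta\subset U$.

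### 4.4. The circle method

From now on $e$ is large in terms of $n$; otherwise Theorem A is vacuous for large enough $\kappa$. Put $r=\lfloor e/2\rfloor$.

**Proposition 4.4.** *The map $H_i(M^{\rm fr})\to H_i(V^\Theta)$ is an isomorphism for $i\le\delta r-O(1)$.*

*Proof.* Let $\mathfrak M\subset W^*$, the set of major arcs, consist of the functionals of rank at most $r$. Define
$$\mathcal K=\{(x,\alpha)\in U\times W^*:\operatorname{Re}P_\alpha(x)\ge0\}.$$
Let $\mathcal K'$ consist of the pairs $(x,\alpha)\in U\times W^*$ for which $\alpha$ has the form
$$\alpha(f)=\sum_{i=1}^jt_i\frac{f(p_i)}{F(x(p_i))},\qquad 0\le j\le r,\quad t_i>0,\quad [x(p_i)]\in\Theta.$$
For such a pair $P_\alpha(x)=\sum t_i$. So $\mathcal K'\subset\mathcal K|_{\mathfrak M}$, and the $t_i$ stay bounded along convergent sequences. By compactness of $\mathbb P^1$ and $\Theta$, the set $\mathcal K'$ is closed in $\mathcal K$. It contains $V^\Theta\times0$ as an open subset. In the based case no $p_i$ equals $\infty$.

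Steps 1–3 show that each of
$$\mathcal K\setminus\mathcal K|_{\mathfrak M},\qquad\mathcal K|_{\mathfrak M}\setminus\mathcal K',\qquad\mathcal K'\setminus(V^\Theta\times0)$$
has $\operatorname{cd}\le2u-\delta r+O(1)$.

*Step 1: minor arcs.* Apply the sieve with $s=e$, with the relation $x(p)=0$, and with
$$A=\{(x,\alpha)\in V\times(W^*\setminus\mathfrak M):\operatorname{Re}P_\alpha(x)\ge0\}.$$

Let $D$ have $j\le e$ points and equation $h$. On $A_D$ we have $x=hx'$ with $x'\in V'$. Here $V',W'$ are the spaces of §4.1 in degree $e-j$, taken unbased if $\infty\in D$. Then $P_\alpha(x)=P_{\alpha'}(x')$, where $\alpha'=\alpha(h^d\,\cdot)\in W'^*$.

The map $\alpha\mapsto\alpha'$ has fibres of complex dimension at most $dj$. If $Z'$ supports $\alpha'$, then $Z'+dD$ supports $\alpha$, so $\alpha'$ has rank at least $r-dj$. Stratify the possible $\alpha'$ by $\sigma$, and use (F), (6) and Lemma 4.1:
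$$\operatorname{cd}A_D\le2(u-Nj)+2dj-\delta(r-dj)+O(1)\le2u-\delta r-5j+O(1).$$
The last inequality holds since $2N-3d\ge5$.

If $|D|=e+1$, then $x=0$. So $\dim_{\mathbb R}A_D\le2w\le2u-\delta r-5|D|+O(1)$, since $2N-2d\ge8$. The sieve gives the first bound.

*Step 2: major arcs.* Fix $\alpha\in\mathfrak M$, with minimal support $Z$. Put $Z^+=Z$ in the unbased case and $Z^+=Z+\infty$ in the based case. For $x\in U$, membership in the fibre $\mathcal K_\alpha\setminus\mathcal K'_\alpha$ depends only on the jet $x|_{Z^+}$. Let $B$ be the corresponding set of nowhere vanishing jets. We claim that $B$ is null.

Suppose some $p$ has multiplicity $m+1\ge2$ in $Z^+$. Then $\mathcal K'_\alpha$ is empty, by uniqueness of the minimal support. By minimality of $Z$, the $m$-th Taylor coefficient $x_m$ of $x$ at $p$ enters $P_\alpha(x)$ through a nonzero multiple of $\nabla F(x(p))\cdot x_m$. As $X$ is smooth, $\nabla F(x(p))\ne0$. Forgetting $x_m$ therefore fibres $B$ in closed half-spaces.

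Otherwise $Z=p_1+\dots+p_j$ is reduced, and avoids $\infty$ in the based case. In suitable trivializations, $P_\alpha(x)=\sum F(v_i)$ with $v_i=x(p_i)$. Up to a factor $\mathbb C^*$ in the based case,
$$B=\Big\{v\in(\mathbb C^N\setminus0)^j:\sum\operatorname{Re}F(v_i)\ge0\Big\}\setminus\Lambda^j.$$
The closed subset $\Omega^j\setminus\Lambda^j$ is null, by Lemma 4.3 and the Künneth formula. Partition the rest according to the first $i$ with $\operatorname{Re}F(v_i)<0$. On each piece, the map forgetting the length $|v_i|$ has fibres that are empty or half-open intervals. This proves the claim.

Apply the sieve to the preimage $A\subset V$ of $B$, with the relation $x(p)=0$ and with $s=e-r$. If $|D|\le s$, then $|D|+\deg Z^+\le e+1$. By interpolation, $A_D$ is either empty or the product of $B$ with a vector space, so it is null. If $|D|=s+1$, then $\dim_{\mathbb R}A_D\le2u-2N|D|+O(1)$. Since $N\ge7$ and $s\ge r$,
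$$\operatorname{cd}(\mathcal K_\alpha\setminus\mathcal K'_\alpha)\le2u-9r+O(1).$$
As $\dim_{\mathbb R}\mathfrak M\le4r$, (F) gives the second bound.

*Step 3.* Project $\mathcal K'\setminus(V^\Theta\times0)$ to $U\setminus V^\Theta$. If $x$ sends at most $r$ points into $\Theta$, the fibre is a nonzero closed orthant. By interpolation, the other $x$ form a set of real codimension at least $(n-2)(r+1)$. All fibres have dimension at most $3r$. So $\operatorname{cd}\le2u-(n-5)r$, which suffices because $n\ge6$.

*Step 4: identification of the map.* Put $U_1=V^\Theta\setminus(M\setminus M^{\rm fr})$. Restriction to closed subsets and extension by zero give a commutative square
$$\begin{array}{ccc}H_c^k(\mathcal K|_{U_1})&\longrightarrow&H^k_c(U_1\times0)\\ \downarrow&&\downarrow\\ H^k_c(\mathcal K)&\longrightarrow&H_c^k(\mathcal K').\end{array}$$
The fibres of $\mathcal K\to U$ are $W^*$ over $M$ and half-spaces elsewhere. So the left arrow is $H_c^{k-2w}(M^{\rm fr})\to H_c^{k-2w}(M)$. By (3),
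$$\dim_{\mathbb C}(M\setminus M^{\rm fr})\le u-w-e+O(1).\tag{7}$$
Together with Steps 1–3, this shows that the left, bottom and right arrows are isomorphisms for $k\ge2u-\delta r+O(1)$. Hence so is the top arrow.

To identify it, let $K=\{(f,\alpha)\in W\times W^*:\operatorname{Re}\alpha(f)\ge0\}$, with projection $p$ to $W$. Restriction to $W\times0$ gives a morphism
$$\mathbb Z_{\{0\}}[-2w]=Rp_!\mathbb Z_K\longrightarrow\mathbb Z_W,$$
that is, a class in $H^{2w}_{\{0\}}(W)=\mathbb Z$. This class is a generator, because $K\setminus(W\times0)$ is fibred in half-spaces over $W^*\setminus0$ and so is null.

The top arrow is induced by the pullback of this morphism along $\Phi:U_1\to W$. This map is transverse to $0$, so the pullback is the Thom class of $M^{\rm fr}$, up to sign. The top arrow is therefore Poincaré dual, up to sign, to $H_{2u-k}(M^{\rm fr})\to H_{2u-k}(U_1)$. Finally, $H_i(U_1)=H_i(V^\Theta)$ in our range, by (7). ∎

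### 4.5. Continuous maps

Let $\mathcal E$ be the Banach space of continuous sections of $\mathcal O(e)^N$, with the condition at $\infty$ in the based case.

**Lemma 4.5.** *The map $H_i(V^\Theta)\to H_i(\mathcal E^\Theta)$ is an isomorphism for $i\le e-O(1)$.*

*Proof.* By Stone–Weierstrass, there are finite-dimensional real spaces of semialgebraic sections $V=E_0\subset E_1\subset\cdots$, each a hyperplane in the next, whose union is dense in $\mathcal E$. Since $\mathcal E^\Theta$ is open, any compact family in it can be moved into some $E_m^\Theta$ by a small straight-line homotopy. So $H_*(\mathcal E^\Theta)=\varinjlim H_*(E_m^\Theta)$.

Let $A$ be either closed half of $E_{m+1}$ bounded by $E_m$. Apply the sieve with the relation $x(p)\in\hat\Theta$ and with $s=e-1$. For $|D|\le e$, evaluation at $D$ has the same image on $V$ as on $E_{m+1}$. Hence it fibres $A_D$ in half-spaces, and $A_D$ is null. For $|D|=e$, the codimension of $A_D$ is at least $n(e-1)$. Thus
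$$\operatorname{cd}A^\circ\le\dim A-(n-5)e+O(1).$$

The set $A^\circ$ is a manifold with boundary $E_m^\Theta$. Lefschetz duality gives $H_i(A^\circ,E_m^\Theta)=0$ for $i\le e-O(1)$, uniformly in $m$. Applying this to both halves gives $H_i(E_{m+1}^\Theta,E_m^\Theta)=0$ in the same range. ∎

The space $\mathcal E^\Theta$ is a principal bundle over the space of degree $e$ maps $S^2\to\mathbb P^n\setminus\Theta$, based or unbased as appropriate. Its structure group is $\mathrm{Map}(S^2,\mathbb C^*)\simeq\mathbb C^*$. Take homotopy quotients by $\mathbb C^*$ in Proposition 4.4 and Lemma 4.5, and use Lemma 4.3(1). We conclude that the inclusion
$$M^{\rm fr}/\mathbb C^*\longrightarrow\Omega_e^2X\quad\text{or}\quad\mathrm{Map}_e(S^2,X)\tag{8}$$
is an integral homology isomorphism in degrees at most $\delta e/2-O(1)$.

### 4.6. Homotopy groups and non-free curves

By Hamm's theorem [Ha], the link of an $m$-dimensional complete intersection singularity is $(m-2)$-connected. Removing the strata of a Whitney stratification one at a time gives the following consequence.

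**(H)** If $Q$ is a local complete intersection and $Z\subset Q$ is a closed algebraic subset of codimension at least $m$, then the pair $(Q,Q\setminus Z)$ is $(m-1)$-connected.

In the unbased case, let $Q=\Phi^{-1}(0)$. It is contractible, being a cone. In the based case, let $Q\subset\Phi^{-1}(0)$ be the slice on which $x(\infty)$ is a fixed nonzero vector. It is contracted by $x(t)\mapsto z^ex(t/z)$ as $z\to0$.

Write nonzero points of $Q$ as $x=hx'$ with $\deg h=j$, as before. The locus with $j\ge1$ and $x'$ free has dimension $j(N-d-1)\ge3$ less than the expected dimension of $Q$. By (3), the locus with $x'$ non-free has dimension at least $e-O(1)$ less than expected.

So $Q$ is a complete intersection, and its locus of free maps without base points has complement of codimension at least $3$. By (H), that locus is connected and simply connected. Hence so is $M^{\rm fr}/\mathbb C^*$.

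The targets in (8) are simply connected too, because $\pi_1(X)=\pi_3(X)=0$ by the Lefschetz theorem. By Whitehead's theorem, (8) is $(\delta e/2-O(1))$-connected. By (H) and (7), the inclusion $M^{\rm fr}/\mathbb C^*\subset M/\mathbb C^*$ is $(e-O(1))$-connected. This proves Theorem A. ∎

## 5. Proof of Theorem C

Put $k=d-1$. Let $V$ be the space of $N$-tuples of polynomials of degree at most $e$, and let $W=H^0(\mathcal O(de+b))$. Define $u,w,P_\alpha,\sigma(\alpha)$ and rank as in §4.1. Implied constants may now depend on $F$ and $q$.

For a nontrivial additive character $\psi$, the number of solutions is
$$q^{u-w}\sum_{\alpha\in W^*}S(\alpha),\qquad S(\alpha)=q^{-u}\sum_{x\in V}\psi(P_\alpha(x)).$$
We quote two estimates, valid for every $N$ when the characteristic exceeds $d$ and $q>k^2$:
$$|S(\alpha)|\ll(k/\sqrt q)^{\sigma(\alpha)},\qquad\sigma(\alpha)\ge\frac Nk\min\{\operatorname{rk}\alpha,\,e+1\}-O(1).\tag{9}$$
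The first is [HL, Theorem 7], which rests on work of Katz and of Wan–Zhang. The second is [HL, Lemma 5 and Proposition 10].

The new input is the following bound. Like Hase-Liu we use convex weights, but we degenerate $\alpha$ together with $x$.

**Proposition 5.1.** *Put $\theta=2k/N$. Over $\overline{\mathbb F}_q$, the variety $T_s=\{\alpha:\sigma(\alpha)\le s\}$ has dimension at most $\theta s+b$.*

*Proof.* After translating $t$, we may assume $F|_{t=0}$ is smooth. Its gradient $g$ vanishes only at $0$. Write $x=\sum x_it^i$ and $\alpha_j=\alpha(t^j)$. The critical locus is given by the vector equations $\alpha(t^l\nabla F(x))=0$ for $0\le l\le e$.

*Degeneration.* Define $\phi$ by $\phi(0)=0$ and $\phi(j)-\phi(j-1)=\lceil j/d\rceil+\lceil(j-1)/d\rceil$. Give $x_i$ the weight $i(i+1)-Ci$ and $\alpha_j$ the weight $Cj-\phi(j)$. For a large integer $C$, the terms of lowest weight in each equation come from $g$.

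Consider the terms $\alpha_{l+m}x_{i_1}\cdots x_{i_k}$ of equation $l$, where $\sum i_a=m$. For fixed $m$, the weight is least exactly when the $i_a$ differ by at most one. From $m-1$ to $m$, this least weight changes by
$$2\lceil m/k\rceil-\lceil(l+m)/d\rceil-\lceil(l+m-1)/d\rceil.$$
This quantity is:

- nonpositive for $m\le k(l-1)$, and equal to $-1$ at $m=k(l-1)$;
- zero for $k(l-1)<m\le kl$;
- nonnegative for $m>kl$, and equal to $1$ at $m=kl+1$.

So the lowest weight parts of the equations are
$$\alpha_0\,g(x_0)=0,\qquad\beta_l\big(g(x_{l-1}+tx_l)\big)=0\quad(1\le l\le e),\tag{10}$$
where $\beta_l(t^i)=\alpha_{d(l-1)+1+i}$ for $0\le i\le k$. The $\beta_l$ involve disjoint sets of coordinates of $\alpha$.

Rescaling by the weights gives a family of systems over $\mathbb A^1$, homogeneous in $x$ and in $\alpha$. Its special member is (10), and its other members are isomorphic to the original system. The locus where the solution cone has codimension at most $s$ is closed in $\mathbb A^1\times W^*$ and conical in $\alpha$. By semicontinuity of fibre dimension, it suffices to prove the proposition for (10).

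*The limit system.* Put $n_0=0$ if $\alpha_0=0$, and $n_0=1$ otherwise. For $l\ge1$, put $n_l=0$ if $\beta_l=0$, put $n_l=2$ if $\beta_l(1)\beta_l(t^k)\ne0$, and put $n_l=1$ otherwise. The $\alpha$ with given $(n_l)$ form a set of dimension at most $k\sum n_l+b$. So it suffices to show that each component $\Gamma$ of the solution set of (10) has codimension at least $\frac N2\sum n_l$.

Let $m_l$ be the dimension of the projection of $\Gamma$ to $x_l$. Let $\Gamma_l$ be the closure of its projection to $(x_{l-1},x_l)$, and let $f_l,f'_l$ be the generic fibre dimensions of the two projections of $\Gamma_l$. Counting transcendence degrees from each end of the chain gives
$$2\dim\Gamma\le m_0+m_e+\sum_{l=1}^e(f_l+f'_l).$$
Clearly $m_0+m_e\le N(2-n_0)$. We claim that $f_l+f_l'\le N(2-n_l)$, which finishes the proof.

For $n_l=0$ the claim is trivial. For $n_l=2$, fixing either variable leaves equations whose leading part in the other is a nonzero multiple of $g$. So both projections have finite fibres.

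For $n_l=1$, the characteristic exceeds $k$, so we can choose scalars with $\beta_l((\xi+\zeta t)^k)\ne0$. The cone defined by equation $l$ then meets the $N$-dimensional subspace $\{(\xi z,\zeta z)\}$ only at $0$. Hence $f_l+f_l'\le\dim\Gamma_l\le N$. ∎

**Lemma 5.2.** *For $0\le s\le u$, we have $\#T_s(\mathbb F_q)\le d^uq^{\theta s+b}$.*

*Proof.* Choose a general affine subspace $A\subset V$ of dimension $s$ over $\overline{\mathbb F}_q$. It meets the critical locus of $P_\alpha$ for each of the finitely many $\alpha\in T_s(\mathbb F_q)$. The incidence variety
$$I=\{(x,\alpha)\in A\times W^*:x\text{ is a critical point of }P_\alpha\text{ on }V\}$$
is cut out by $u$ equations of degree $d$.

As $A$ is general, the part of $I$ with $\sigma(\alpha)=s'\ge s$ has dimension at most $\theta s'+b+s-s'\le\theta s+b$. The rest of $I$ projects into $T_s$. So the closure of the projection of $I$ to $W^*$ has dimension at most $\theta s+b$, and it contains $T_s(\mathbb F_q)$. By Bézout's inequality, the degrees of its components sum to at most $d^u$. An affine variety of dimension $m$ and degree $\Delta$ has at most $\Delta q^m$ points with coordinates in $\mathbb F_q$. ∎

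Put $z=kq^{\theta-1/2}$. The hypotheses on $N$ and $q$ give $z\le k/d^d<d^{-k}$. By (9) and Lemma 5.2,
$$\sum_{\operatorname{rk}\alpha>e}|S(\alpha)|\ll d^{Ne}\sum_{s\ge Ne/k-O(1)}z^s\ll(d^kz)^{Ne/k},$$
which decays exponentially in $e$.

For $r\le e$ there are at most $2q^{2r}$ functionals of rank $r$. By (9), the sum of $|S(\alpha)|$ over them is $O(z^{Nr/k})$. Each such $\alpha$ has a unique minimal support $Z$, and $S(\alpha)$ is the normalized complete exponential sum modulo $Z$.

Hence $\sum_{\operatorname{rk}\alpha\le e}S(\alpha)$ is the usual singular series, truncated to divisors of degree at most $e$. That series converges absolutely, with an exponentially small tail. By the Chinese remainder theorem and orthogonality of characters, its sum is the product $\mathfrak S$ of the local densities. This proves Theorem C. ∎
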